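# The GHS inequality and absence of phase transition for the random field Ising model with a small mean

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the ferromagnetic Ising model in a random external field that takes both signs. We prove that the Griffiths–Hurst–Sherman (GHS) inequality holds after averaging over the field, on every graph and for all couplings, under a single-site condition on the field. For independent Gaussian fields measured in units of temperature, the condition is that the mean is at least six times the variance. The fraction of negative fields may therefore be arbitrarily close to $1/2$. For general graphs this condition is optimal up to the constant.

We apply this on $\mathbb Z^d$ with Gaussian fields of mean $H$ and variance $\epsilon^2$. In every dimension, the Gibbs measure is unique and the boundary influence decays exponentially when $|H|>8\epsilon^2/T$. If $\epsilon\le 1/2$ and $|H|\ge 8\epsilon^2\ln(1/\epsilon)$, the same holds at every temperature $T\ge0$.

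## 1 Introduction

The ferromagnetic Ising model has no phase transition in a non-zero uniform field. This follows from the Lee–Yang theorem [LY52, LM72], and also from the GHS inequality [GHS70, Pre74]. The boundary influence then decays exponentially [Ott20]. These arguments work at every temperature, but they need a field of one sign.

For the random field Ising model (RFIM), the predictions of Imry and Ma [IM75] are now theorems. In two dimensions the Gibbs measure is unique [AW90] and the boundary influence decays exponentially [DX21, AHP20]. For $d\ge3$ and a weak centered field, long-range order exists at low temperature [Imb85, BK88, DZ24], and in fact at every temperature below the pure critical temperature $T_c$ [DLX24]. Exponential decay for $d\geq 3$ is known for strong fields [FI84, Ber85, CJN18], and for $T>T_c$ by the inequality of Ding, Song and Sun [DSS23].

These results leave open a basic question: **does a non-zero mean destroy the phase transition of the RFIM?** Convexity of the free energy gives uniqueness for all but countably many values of the mean. It neither locates the exceptional values nor gives a rate of decay. To our knowledge, for $d\ge3$ no earlier result excludes a transition at all temperatures when the mean is much smaller than the standard deviation.

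The work of Hao, Huang and Xia [HHX25] suggests the right scale. They show that for $T\le T_c$ the planar FK-Ising measure starts to feel a centered field of variance $\epsilon^2$ when $\epsilon^2$ times the volume of the largest cluster is of order one. A uniform field $H$ is felt when $H$ times this volume is of order one. One may thus hope that a mean of order $\epsilon^2$, rather than $\epsilon$, already dominates the disorder. We prove this at the level of correlation inequalities.

### 1.1 The Griffiths inequalities: a warm-up

Let $V$ be a finite set with couplings $J_{uv}\ge0$. Write $\langle\cdot\rangle_h$ for the Ising expectation with external field $h\in\mathbb R^V$, with the temperature absorbed into $J$ and $h$ (see Section 2.2). We write $\mathbb E$ for the average over the field.

**Definition 1.1.** Let $K\ge0$. A random vector $h\in\mathbb R^V$ with all exponential moments finite is **$K$-positive** if, for every $x\in V$,
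$$\mathbb E\big[h_xe^{-Kh_x}\,\big|\,(h_y)_{y\ne x}\big]\ge0\quad\text{almost surely}.\tag{1.1}$$

Deterministic non-negative fields are $K$-positive for every $K$. Independent Gaussian fields with means $a_x$ and variances $v_x$ are $K$-positive exactly when $a_x\ge Kv_x$. Independent fields uniform on $\{a-s,a+s\}$ are $K$-positive exactly when $a\ge s\tanh(Ks)$.

**Theorem 1.2.** *If $h$ is $4$-positive, then $\mathbb E\langle\sigma_x\rangle_h$ is non-negative and non-decreasing in each coupling.*

### 1.2 Main results

Let $\operatorname{dist}$ be the distance in the graph whose edges are the pairs with $J_{uv}>0$.

**Theorem 1.3.** *Let $h$ be $6$-positive. For all ferromagnetic couplings and all $x,y,z\in V$,*
$$\mathbb E\langle\sigma_x;\sigma_y;\sigma_z\rangle_h\le0.\tag{1.2}$$
*Moreover, for every constant $\delta>0$,*
$$\mathbb E\langle\sigma_x;\sigma_y\rangle_{h+\delta}\le(\cosh\delta)^{-2(\operatorname{dist}(x,y)+1)},\qquad \sum_{y\in V}\mathbb E\langle\sigma_x;\sigma_y\rangle_{h+\delta}\le\frac1\delta .\tag{1.3}$$

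For Gaussian averages we have $\partial_{v_y}=\frac12\partial_{a_y}^2$, so (1.2) has the following consequence.

**Corollary 1.4.** *For independent Gaussian fields, in the region where $a_y\ge6v_y$ for all $y$, the magnetization $\mathbb E\langle\sigma_x\rangle_h$ is concave under uniform shifts of the means and non-increasing in each variance.*

Under a slightly stronger condition, the correlations are dominated by those of a model without disorder.

**Theorem 1.5.** *Let $h$ be $8$-positive with independent coordinates, and put $\bar h_x=-\frac16\ln\mathbb Ee^{-6h_x}$. Then $\bar h\ge0$, and for all $x,y\in V$,*
$$\mathbb E\langle\sigma_x;\sigma_y\rangle_h\le\langle\sigma_x;\sigma_y\rangle_{\bar h}.$$
*For Gaussian fields, $\bar h_x=a_x-3v_x$.*

Now consider the nearest-neighbor RFIM on $\mathbb Z^d$ at temperature $T$. The field is $H+\epsilon g_x$, where the $g_x$ are i.i.d. standard Gaussian variables. Let $m(T,N,H,\epsilon)$ be the averaged **boundary influence** at the center of the box $\Lambda_N$, defined in Section 2.2.

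**Theorem 1.6.** *Let $d\ge1$ and $\epsilon>0$. Suppose that one of the following holds:*

*(a) $T>0$ and $|H|>8\epsilon^2/T$;*

*(b) $T\ge0$, $\epsilon\le1/2$ and $|H|\ge8\epsilon^2\ln(1/\epsilon)$.*

*Then there is $c=c(d,T,H,\epsilon)>0$ such that $m(T,N,H,\epsilon)\le c^{-1}e^{-cN}$ for all $N$.*

**Corollary 1.7.** *Under (a) or (b), the Gibbs measure (the ground state if $T=0$) is almost surely unique. For $T>0$, the quenched free energy is infinitely differentiable in $H$ on $\{|H|>6\epsilon^2/T\}$.*

Our last result shows that on general graphs the mean must be at least a constant multiple of the variance. Below this scale, first-order transitions occur.

**Proposition 1.8.** *There is $c>0$ such that the following holds for every $v\in(0,1]$. There exist $a_*\ge cv$ and a sequence of finite ferromagnets with marked vertices $x_n$ such that, for i.i.d. Gaussian fields of mean $a$ and variance $v$,*
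$$\limsup_{n}\mathbb E\langle\sigma_{x_n}\rangle_h\le0.6\ \text{ if }a<a_*,\qquad \liminf_{n}\mathbb E\langle\sigma_{x_n}\rangle_h\ge0.9\ \text{ if }a>a_*.$$

**Remark 1.9.** We do not prove uniqueness for every $H\ne0$ on $\mathbb Z^d$. Proposition 1.8 shows that an argument valid for all ferromagnets cannot do so. We also make no claim about analyticity, and the constants $4$, $6$ and $8$ are not optimized.

**Remark 1.10.** The expansions we use are classical: Ginibre's change of variables [Gin70], the FK expansion [ES88], and the random current formula for the truncated two-point function [GHS70, Aiz82, ABF87]. The new step combines them to write the relevant quantities as $\sum_xh_xF_x(h)$ plus a non-negative term. Each $F_x$ is non-negative for *all real* fields, and its logarithmic derivatives are bounded by an absolute constant. The disorder can then be averaged one site at a time.

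Controlling how the partition function responds to a change of the field is also central in [DZ24]. Averaged Griffiths inequalities are known for spin glasses on the Nishimori line [MNC04]. Those rest on a gauge symmetry that is absent here.

### 1.3 Organization of the paper

Section 2 collects notation and the classical expansions. Section 3 proves the basic positivity estimate and Theorem 1.2. Theorems 1.3 and 1.5 are proved in Section 4. Section 5 treats the minus boundary condition, which is not covered by Definition 1.1, and proves Theorem 1.6 and Corollary 1.7. Section 6 proves Proposition 1.8.

## 2 Preliminaries and notation

### 2.1 Notation

For $h\in\mathbb R^V$ and $A\subset V$, let $h_A=\sum_{x\in A}h_x$. Let $\Lambda_r(x)=(x+[-r,r]^d)\cap\mathbb Z^d$ and $\Lambda_r=\Lambda_r(o)$, where $o$ is the origin. For $A\subset\mathbb Z^d$, let $\partial_{ext}A$ be the set of vertices outside $A$ with a neighbor in $A$.

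### 2.2 The model and its basic properties

For $A\subset V$, define
$$Z_A(h)=2^{-|A|}\sum_{\sigma\in\{-1,1\}^A}\exp\Big(\sum_{\{u,v\}\subset A}J_{uv}\sigma_u\sigma_v+\sum_{u\in A}h_u\sigma_u\Big),\qquad Z_\emptyset=1 .$$
Let $\langle\cdot\rangle_{A,h}$ be the corresponding expectation. We omit $A$ when $A=V$. The truncated correlations are
$$\langle\sigma_{x_1};\dots;\sigma_{x_k}\rangle_h=\partial_{h_{x_1}}\cdots\partial_{h_{x_k}}\ln Z_V(h).$$

On $\mathbb Z^d$ we take $J_{uv}=1/T$ for neighbors and $h_x=(H+\epsilon g_x)/T$. Let $\mu^\pm_{A,h}$ and $\langle\cdot\rangle^\pm_{A,h}$ be the measure and expectation with all spins outside $A$ fixed to $\pm1$. The boundary influence is
$$m(T,N,H,\epsilon)=\tfrac12\,\mathbb E\big(\langle\sigma_o\rangle^+_{\Lambda_N,h}-\langle\sigma_o\rangle^-_{\Lambda_N,h}\big).$$
At $T=0$ we use the finite-volume ground states. These are almost surely unique, so $m(0,N,H,\epsilon)$ is the limit as $T\downarrow0$.

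The FKG inequality, the comparison of boundary conditions (CBC) and the domain Markov property (DMP) hold for these spin measures with any real field. In particular, $0\le\langle\sigma_x;\sigma_y\rangle_h\le1$.

### 2.3 The FK expansion and the Edwards–Sokal coupling

Write $e^{J\sigma_u\sigma_v}=e^{-J}(1+(e^{2J}-1)\mathbf 1_{\sigma_u=\sigma_v})$ and expand the product over edges. For non-negative couplings and any real field $\gamma$, this gives
$$\sum_\sigma\sigma_y\,e^{\sum J_{uv}\sigma_u\sigma_v+\sum\gamma_u\sigma_u}=\sum_\omega c(\omega)\sinh(\gamma_{\mathcal C_y})\prod_{\mathcal C\ne\mathcal C_y}\cosh(\gamma_{\mathcal C}).\tag{2.1}$$
Here $\omega$ runs over sets of open edges, $\mathcal C$ runs over the clusters of $\omega$, and $\mathcal C_y$ is the cluster of $y$. The coefficients $c(\omega)\ge0$ do not depend on $\gamma$.

The same expansion gives the Edwards–Sokal coupling [ES88] for $\mu^-_{\Lambda_N,h}$:
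$$\pi_h(\sigma,\omega)\propto e^{\sum_{x\in\Lambda_N}h_x\sigma_x}\prod_{\{u,v\}\in\omega}(e^{2/T}-1)\mathbf 1_{\sigma_u=\sigma_v}.\tag{2.2}$$
In (2.2), $\sigma=-1$ outside $\Lambda_N$, and $\omega$ is a set of edges with at least one endpoint in $\Lambda_N$.

### 2.4 The random current formula

The following formula is standard for non-negative fields. We need it for fields of both signs.

**Lemma 2.1.** *There are numbers $W_{xy}(S)\ge0$, independent of the field, such that for every $h\in\mathbb R^V$,*
$$\langle\sigma_x;\sigma_y\rangle_h=\sum_{S\subset V}W_{xy}(S)\Big(\frac{Z_{V\setminus S}(h)}{Z_V(h)}\Big)^2 .\tag{2.3}$$
*Moreover, $W_{xy}(S)=0$ unless $S$ is connected and contains $x$ and $y$.*

*Proof.* First let $h\ge0$. Add a ghost vertex $\mathfrak g$ with $J_{u\mathfrak g}=h_u$. A current $\mathbf n$ assigns a non-negative integer to each edge and has weight $w(\mathbf n)=\prod_eJ_e^{\mathbf n_e}/\mathbf n_e!$. Let $\partial\mathbf n$ be its set of vertices of odd degree. Then $Z_V(h)=\sum_{\partial\mathbf n=\emptyset}w(\mathbf n)$, and the switching lemma [GHS70, Aiz82] gives
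$$Z_V(h)^2\langle\sigma_x;\sigma_y\rangle_h=\sum_{\partial\mathbf n_1=\{x\}\triangle\{y\},\ \partial\mathbf n_2=\emptyset}w(\mathbf n_1)w(\mathbf n_2)\,\mathbf 1\{y\not\leftrightarrow\mathfrak g\text{ in }\mathbf n_1+\mathbf n_2\}.$$

Split the sum according to the cluster $S$ of $y$ in $\mathbf n_1+\mathbf n_2$. This cluster contains $x$, and both currents vanish on all edges leaving it, including the ghost edges. The sum over the currents inside $S$ is a number $W_{xy}(S)\ge0$ that does not involve $h$. The sum over the currents outside $S$ is $Z_{V\setminus S}(h)^2$. This proves (2.3) for $h\ge0$.

After multiplication by $Z_V(h)^2$, both sides of (2.3) are entire functions of $h$. The identity therefore holds for all real $h$. ∎

## 3 Proof of Theorem 1.2

### 3.1 Obtaining positivity from a single site

**Definition 3.1.** Let $\mathcal L_K$ be the set of continuous functions $F:\mathbb R^V\to[0,\infty)$ of at most exponential growth such that $e^{Kh_x}F(h)$ is non-decreasing in $h_x$, for every $x\in V$.

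The class $\mathcal L_K$ grows with $K$. It is closed under non-negative linear combinations and under translations of $h$. If $F\in\mathcal L_K$ and $F'\in\mathcal L_{K'}$, then $FF'\in\mathcal L_{K+K'}$.

Suppose $Z$ is a non-zero, non-negative combination of functions $e^{\sum\ell_xh_x}$ with $\ell\in[-1,1]^V$. Then $|\partial_{h_x}\ln Z|\le1$, so both $Z$ and $1/Z$ belong to $\mathcal L_1$. This applies to every partition function. In particular, **the probability of any event under an Ising or Edwards–Sokal measure belongs to $\mathcal L_2$** as a function of $h$.

**Lemma 3.2.** *Suppose that $h$ has all exponential moments and satisfies (1.1) at the vertex $x$. Then for every $F\in\mathcal L_K$,*
$$\mathbb E\big[h_xF(h)\,\big|\,(h_y)_{y\ne x}\big]\ge0 .$$

*Proof.* Let $h^0$ be $h$ with its $x$-coordinate replaced by $0$. Since $e^{Kh_x}F(h)$ is non-decreasing in $h_x$, we have
$$h_xF(h)\ge h_xe^{-Kh_x}F(h^0)$$
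for either sign of $h_x$. Take the conditional expectation and use (1.1). ∎

**Lemma 3.3.** *Let $h$ be $K$-positive and let $0\le K'\le K$.*

*(i) The vector $h$ is $K'$-positive. Its restriction to a subset of $V$ is $K$-positive, and so is $h+b$ for deterministic $b\ge0$.*

*(ii) If $F\in\mathcal L_{K'}$ and $\mathbb EF(h)>0$, then $h$ is $(K-K')$-positive under the law reweighted by $F(h)/\mathbb EF(h)$.*

*Proof.* For (ii), apply Lemma 3.2 to $e^{-(K-K')h_x}F(h)\in\mathcal L_K$. The case $F=1$ gives the first claim of (i). The second claim is the tower property, and the third is immediate from (1.1). ∎

### 3.2 Comparing two Ising models

Fix a set $U\subset V$, a deterministic vector $b\ge0$ and couplings $0\le J'\le J$. We compare two models on $V$:

- the first has couplings $J$ and field $h+b$, with partition function $Z$ and expectation $\langle\cdot\rangle$;
- the second has couplings $J'$ and field $h\mathbf 1_{V\setminus U}+b$, with partition function $Z'$ and expectation $\langle\cdot\rangle'$.

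**Lemma 3.4.** *For each $y\in V$ there are functions $P$ and $(P_x)_{x\in V}$ in $\mathcal L_2$ such that, for all $h\in\mathbb R^V$,*
$$ZZ'\big(\langle\sigma_y\rangle-\langle\sigma_y\rangle'\big)=P(h)+\sum_{x\in V}h_xP_x(h).\tag{3.1}$$
*If $y\notin U$, then $P_y=0$.*

*Proof.* Write the left-hand side as a sum over pairs $(\sigma,\sigma')$. Following [Gin70], substitute $\sigma'_x=\tau_x\sigma_x$. The sum becomes
$$4^{-|V|}\sum_\tau(1-\tau_y)\sum_\sigma\sigma_y\exp\Big(\sum_{\{u,v\}}(J_{uv}+J'_{uv}\tau_u\tau_v)\sigma_u\sigma_v+\sum_x\gamma_x\sigma_x\Big),$$
where
$$\gamma_x=k_xh_x+(1+\tau_x)b_x,\qquad k_x=1+\tau_x\mathbf 1_{x\notin U}\in\{0,1,2\}.$$

For each $\tau$ the couplings are non-negative, so (2.1) applies to the inner sum. We also have $\sinh t=\frac t2\int_{-1}^1e^{\lambda t}\,d\lambda$. Hence the left-hand side of (3.1) is a non-negative combination, with coefficients independent of $h$, of terms
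$$\Big(\sum_{x\in\mathcal C_y}k_xh_x+\sum_{x\in\mathcal C_y}(1+\tau_x)b_x\Big)Q(h),\qquad Q(h)=\int_{-1}^1e^{\lambda\gamma_{\mathcal C_y}}d\lambda\prod_{\mathcal C\ne\mathcal C_y}\cosh(\gamma_{\mathcal C}).$$

Each vertex lies in exactly one cluster, so $|\partial_{h_x}\ln Q|\le k_x\le2$. Thus $Q\in\mathcal L_2$, and collecting terms gives (3.1). Finally, only $\tau_y=-1$ contributes, and in that case $k_y=0$ if $y\notin U$. ∎

Multiplying (3.1) by $F$ and applying Lemma 3.2 to each term gives the basic estimate.

**Proposition 3.5.** *Let $K\ge2$, let $h$ be $K$-positive and let $F\in\mathcal L_{K-2}$. Then*
$$\mathbb E\big[F\,ZZ'\big(\langle\sigma_y\rangle-\langle\sigma_y\rangle'\big)\big]\ge0 .$$
*If $y\notin U$, condition (1.1) is not needed at the vertex $y$.*

*Proof of Theorem 1.2.* Apply Proposition 3.5 with $K=4$, $b=0$ and $F=1/(ZZ')\in\mathcal L_2$. The choice $U=\emptyset$ gives monotonicity in the couplings. The choice $U=V$ gives non-negativity, since then $\langle\sigma_y\rangle'=0$. ∎

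## 4 The GHS inequality and its consequences

### 4.1 Proof of Theorem 1.3

We show that, after averaging, each term of (2.3) decreases when the field is raised.

Fix $S\subset V$. In the setting of Section 3.2, take $U=S$ and $J'_{uv}=J_{uv}\mathbf 1_{u,v\notin S}$. In the second model each $x\in S$ is an isolated spin with field $b_x$, so
$$Z=Z_V(h+b),\qquad Z'=Z_{V\setminus S}(h+b)\prod_{x\in S}\cosh b_x .$$
Let $f_S(b)=\mathbb E[(Z'/Z)^2]$ for $b\ge0$. The moment assumption allows differentiation under the expectation, which gives
$$\partial_{b_z}f_S(b)=-2\,\mathbb E\Big[\frac{Z'}{Z^3}\cdot ZZ'\big(\langle\sigma_z\rangle-\langle\sigma_z\rangle'\big)\Big].$$

Since $Z'/Z^3\in\mathcal L_4$, Proposition 3.5 with $K=6$ shows that this derivative is non-positive. Hence $f_S(b)\le f_S(0)$. By Lemma 2.1,
$$\mathbb E\langle\sigma_x;\sigma_y\rangle_{h+b}=\sum_S\frac{W_{xy}(S)f_S(b)}{\prod_{u\in S}\cosh^2b_u}\le\sum_S\frac{W_{xy}(S)f_S(0)}{\prod_{u\in S}\cosh^2b_u}.\tag{4.1}$$
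The same lemma gives $\sum_SW_{xy}(S)f_S(0)=\mathbb E\langle\sigma_x;\sigma_y\rangle_h\le1$.

In particular, $\mathbb E\langle\sigma_x;\sigma_y\rangle_{h+b}\le\mathbb E\langle\sigma_x;\sigma_y\rangle_h$. Taking $b=t\mathbf 1_{\{z\}}$ and differentiating at $t=0$ proves (1.2).

Next take $b\equiv\delta$. Every contributing set has $|S|\ge\operatorname{dist}(x,y)+1$, so (4.1) gives the first bound in (1.3).

Finally, $h+t$ is $6$-positive for every $t\ge0$. By (1.2), the function $t\mapsto\mathbb E\langle\sigma_x\rangle_{h+t}$ is concave on $[0,\infty)$. By Theorem 1.2 it takes values in $[0,1]$. Its derivative at $\delta$ is therefore at most $1/\delta$, which is the second bound in (1.3). ∎

### 4.2 Proof of Theorem 1.5

The function $\theta\mapsto\mathbb Ee^{-\theta h_x}$ is convex and has non-positive derivative at $\theta=8$. Hence $\mathbb Ee^{-6h_x}\le1$, that is, $\bar h_x\ge0$.

We replace the coordinates $h_z$ by $\bar h_z$ one at a time. Every intermediate field is $8$-positive with independent coordinates. By Lemma 2.1, it suffices to show that a single replacement does not decrease $\mathbb E[(Z_{V\setminus S}/Z_V)^2]$.

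Fix $S$ and $z$. Set $h_z=t\in\mathbb R$, and let $\mathbb E'$ average over the other coordinates. In Section 3.2 take $b=0$, $U=S\setminus\{z\}$ and $J'_{uv}=J_{uv}\mathbf 1_{u,v\notin S}$. Then
$$Z'=\begin{cases}Z_{V\setminus S}&\text{if }z\notin S,\\ Z_{V\setminus S}\cosh t&\text{if }z\in S.\end{cases}$$

Write $M=\langle\sigma_z\rangle$, $M'=\langle\sigma_z\rangle'$ and $f(t)=\mathbb E'[(Z'/Z)^2]$. Since $\partial_tM=1-M^2$ and $\partial_tM'=1-M'^2$, we obtain
$$f'=-2\,\mathbb E'\Big[\frac{Z'}{Z^3}\cdot ZZ'(M-M')\Big],$$
$$f''+4f'=-2\,\mathbb E'\Big[\frac{Z'}{Z^3}\big(3(1-M)+(1+M')\big)\cdot ZZ'(M-M')\Big].$$

Both $1-M$ and $1+M'$ are twice a probability, so they belong to $\mathcal L_2$. Because $z\notin U$, Proposition 3.5 with $K=8$ applies for every real $t$. It gives $f'\le0$ and $f''+4f'\le0$ on all of $\mathbb R$.

Equivalently, $f$ is a non-decreasing concave function of $e^{-4t}\in(0,\infty)$. It is also positive, so its tangent line at $t=\bar h_z$ has non-negative slope and intercept. Thus, for some $\alpha\in[0,1]$,
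$$f(t)\le f(\bar h_z)\big(1-\alpha+\alpha e^{-4(t-\bar h_z)}\big)\quad\text{for all }t.\tag{4.2}$$

*The case $z\notin S$.* Jensen's inequality gives $\mathbb Ee^{-4h_z}\le e^{-4\bar h_z}$. Then (4.2) yields $\mathbb Ef(h_z)\le f(\bar h_z)$, as required.

*The case $z\in S$.* The quantity to be averaged is now $f(t)/\cosh^2t$. By (4.2), it suffices to prove
$$\mathbb E\frac1{\cosh^2h_z}\le\frac1{\cosh^2\bar h_z},\qquad \mathbb E\frac{e^{-4h_z}}{\cosh^2h_z}\le\frac{e^{-4\bar h_z}}{\cosh^2\bar h_z}.\tag{4.3}$$
With $\zeta=e^{-2h_z}$, the two integrands are $4\zeta/(1+\zeta)^2$ and $4\zeta^3/(1+\zeta)^2$.

The first integrand is at most its value at $\min(\zeta,1)$. This majorant is concave and non-decreasing in $\zeta$, hence concave in $\zeta^3$. It agrees with the integrand at $\zeta=e^{-2\bar h_z}\le1$.

The second integrand is concave in $\zeta^3$, because its derivative in that variable is the decreasing function $4(1+\zeta/3)/(1+\zeta)^3$.

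Since $\mathbb E\zeta^3=e^{-6\bar h_z}$, Jensen's inequality gives both bounds in (4.3). ∎

## 5 Exponential decay of the boundary influence

By symmetry we may assume $H>0$. We first record a consequence of the polynomial growth of $\mathbb Z^d$.

**Lemma 5.1.** *Let $\eta>0$ and let $N$ be large in terms of $\eta$ and $d$. Suppose that, in some edge configuration, an open path joins $x$ to the complement of $\Lambda_{N/2}(x)$. Then there is a set $C$ with $x\in C\subset\Lambda_{N/2}(x)$ and $|C|\ge N/4$ such that $C$ is connected by its open edges and at most $\eta|C|$ open edges leave $C$.*

*Proof.* Let $C_r$ be the open cluster of $x$ inside $\Lambda_r(x)$. Then $|C_r|\ge r$ for $r\le N/2$. There is an integer $r\in[N/4,N/2-1]$ with $|C_{r+1}|\le(1+\eta)|C_r|$. Otherwise we would have $(1+\eta)^{N/4-2}\le(N+1)^d$, which fails for large $N$.

A vertex outside a box has at most one neighbor in that box. The open edges leaving $C_r$ therefore have distinct endpoints in $C_{r+1}\setminus C_r$. Take $C=C_r$. ∎

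### 5.1 The case $H>8\epsilon^2/T$

Put $\delta=H/T-8\epsilon^2/T^2>0$. Then $\tilde h=h-\delta$ is $8$-positive.

The proof has two steps. We show that the FK cluster of the minus boundary stays away from the center of the box. Its complement carries a free boundary condition, and we apply Theorem 1.3 there. Conditioning on this cluster makes the fields dependent, which is why Definition 1.1 allows dependence.

**Lemma 5.2.** *For all large $N$ and all $x\in\Lambda_{N/2}$,*
$$\mathbb E\,\pi_h(x\leftrightarrow\partial_{ext}\Lambda_N)\le e^{-\delta N/4}.$$

*Proof of Theorem 1.6 under (a).* Let $\mathcal D$ be the set of vertices of $\Lambda_N$ not connected to $\partial_{ext}\Lambda_N$ in $\omega$. Given $\mathcal D=D$, the spins in $D$ have the free measure $\langle\cdot\rangle_{D,h}$. If $o\in D$, then CBC gives $\langle\sigma_o\rangle^+_{\Lambda_N,h}\le\langle\sigma_o\rangle^+_{D,h}$. Together with Lemma 5.2, this yields
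$$m(T,N,H,\epsilon)\le|\Lambda_N|e^{-\delta N/4}+\frac12\sum_{D\supset\Lambda_{N/2}}p_D\,\mathbb E_D\big[\langle\sigma_o\rangle^+_{D,h}-\langle\sigma_o\rangle_{D,h}\big].\tag{5.1}$$
Here $p_D=\mathbb E\pi_h(\mathcal D=D)$, the sum is over sets with $p_D>0$, and $\mathbb E_D$ is the disorder average reweighted by $\pi_h(\mathcal D=D)/p_D$.

This weight belongs to $\mathcal L_2$. By Lemma 3.3, the restriction of $\tilde h$ to $D$ is $6$-positive under $\mathbb E_D$.

For $y\in D$, let $b_y$ be $1/T$ times the number of neighbors of $y$ outside $D$. Then
$$\langle\sigma_o\rangle^+_{D,h}-\langle\sigma_o\rangle_{D,h}=\int_0^1\sum_{y\in D}b_y\langle\sigma_o;\sigma_y\rangle_{D,\,\tilde h+tb+\delta}\,dt .$$
Since $D\supset\Lambda_{N/2}$, every $y$ with $b_y>0$ satisfies $\operatorname{dist}(o,y)+1\ge N/2$. Apply (1.3) to the $6$-positive field $\tilde h+tb$. The $\mathbb E_D$-average of the last display is then at most
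$$\frac{2d}T|\Lambda_N|(\cosh\delta)^{-N}.$$
As $\sum_Dp_D\le1$, the right-hand side of (5.1) decays exponentially in $N$. ∎

*Proof of Lemma 5.2.* Let $x\in C\subset\Lambda_N$. By (2.2),
$$\pi_h(\mathcal C_x=C,\ \sigma_x=\pm1)=e^{\pm h_C}A_C(h),$$
with the same function $A_C\in\mathcal L_2$ for both signs. We can write
$$\sinh(\tilde h_C)A_C=\sum_{y\in C}\tilde h_yF,\qquad F=\frac{A_C}2\int_{-1}^1e^{\lambda\tilde h_C}d\lambda\in\mathcal L_3 .$$
Lemma 3.2 gives $\mathbb E[\sinh(\tilde h_C)A_C]\ge0$. Since $h_C=\tilde h_C+\delta|C|$, this says
$$\mathbb E\pi_h(\mathcal C_x=C,\ \sigma_x=-1)\le e^{-2\delta|C|}\,\mathbb E\pi_h(\mathcal C_x=C,\ \sigma_x=1).\tag{5.2}$$

Let $\rho=e^{2/T}-1$. Choose $s\in(0,1)$ and then $\eta>0$ so small that $s^{-\eta}(1+s\rho)^{2d}\le e^\delta$.

On the event $\{x\leftrightarrow\partial_{ext}\Lambda_N\}$ we have $\sigma_x=-1$. Take $C$ from Lemma 5.1 and close the open edges leaving it. The new configuration satisfies $\mathcal C_x=C$ and $\sigma_x=-1$. The total weight of its preimages is at most its own weight times
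$$\sum_{j\le\eta|C|}\binom{2d|C|}{j}\rho^j\le s^{-\eta|C|}(1+s\rho)^{2d|C|}\le e^{\delta|C|}.$$
Combining this with (5.2), we get
$$\mathbb E\pi_h(x\leftrightarrow\partial_{ext}\Lambda_N)\le\sum_{|C|\ge N/4}e^{-\delta|C|}\,\mathbb E\pi_h(\mathcal C_x=C,\ \sigma_x=1)\le e^{-\delta N/4}.\qquad∎$$

### 5.2 The remaining low temperatures

*Proof of Theorem 1.6 under (b).* By case (a), we may assume $T\le8\epsilon^2/H$. Then
$$\frac2T\ge\kappa:=\frac H{4\epsilon^2}.$$
We use a Peierls argument. Its bound is uniform over positive $T$ in this range, so it also holds at $T=0$.

Let $\mathcal M$ be the event that a path of minus spins joins $o$ to $\partial_{ext}\Lambda_N$. Condition on the set of vertices joined to $\partial_{ext}\Lambda_N$ by minus spins. On $\mathcal M^c$, DMP and CBC show that the conditional probability of $\sigma_o=1$ is at least $\mu^+_{\Lambda_N,h}(\sigma_o=1)$. Therefore
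$$m(T,N,H,\epsilon)\le\mathbb E\mu^-_{\Lambda_N,h}(\mathcal M).$$

Apply Lemma 5.1, calling an edge open if both of its endpoints are minus. On $\mathcal M$ there is a connected set $C\ni o$ with $|C|\ge N/4$ for which the following event $\mathcal M_C$ occurs: all spins in $C$ are minus, and at most $\eta|C|$ edges join $C$ to minus spins outside $C$.

On $\mathcal M_C$, flipping the spins in $C$ lowers the energy by at least $2X_C$, where
$$X_C=|\partial_{ext}C|+(H-2\eta)|C|+\epsilon g_C .$$
Hence $\mu^-_{\Lambda_N,h}(\mathcal M_C)\le\min(1,e^{-2X_C/T})\le e^{-\kappa X_C}$. Put
$$p=1-e^{-\kappa},\qquad a=\kappa H-\frac{\kappa^2\epsilon^2}2=\frac{7H^2}{32\epsilon^2}.$$
Averaging over the field gives
$$\mathbb E\mu^-_{\Lambda_N,h}(\mathcal M_C)\le(1-p)^{|\partial_{ext}C|}e^{-(a-2\kappa\eta)|C|}.$$

Assumption (b) implies $p\ge1-\epsilon^2$ and $a\ge14\epsilon^2(\ln2)^2\ge6\epsilon^2$. Since $\epsilon\le1/2$, we have $e^{-a}<p$. We can thus choose $\eta$ so that $\lambda:=e^{-a+2\kappa\eta}/p<1$.

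The quantity $p^{|C|}(1-p)^{|\partial_{ext}C|}$ is the probability that $C$ is the cluster of $o$ in site percolation with parameter $p$. Its sum over connected sets $C\ni o$ is therefore at most $1$. We conclude that $m(T,N,H,\epsilon)\le\lambda^{N/4}$ for large $N$. ∎

### 5.3 Proof of Corollary 1.7

Theorem 1.6 and translation invariance show that the plus and minus states almost surely have the same one-point functions. By monotonicity they coincide, and the Gibbs measure is unique.

For smoothness we follow [Leb72]. The functions $\sum_{a\in A}\sigma_a\pm\prod_{a\in A}\sigma_a$ are increasing. Hence FKG gives, for every real field,
$$\Big|\Big\langle\prod_{a\in A}\sigma_a\,;\prod_{b\in B}\sigma_b\Big\rangle\Big|\le\sum_{a\in A,\,b\in B}\langle\sigma_a;\sigma_b\rangle,$$
where the left-hand side is a covariance.

A truncated correlation is a polynomial in the moments, and it vanishes when all moments factor across a partition of its points into two groups. It follows that for any such partition into groups $A$ and $B$,
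$$|\langle\sigma_{x_1};\dots;\sigma_{x_k}\rangle|\le C_k\sum_{a\in A,\,b\in B}\langle\sigma_a;\sigma_b\rangle .$$

Any $k$ points of diameter $r$ can be split into two groups at distance at least $r/(k-1)$. By (1.3), each derivative in $H$ of $|\Lambda_N|^{-1}\mathbb E\ln Z_{\Lambda_N}$ is therefore bounded uniformly in $N$, on compact subsets of $\{|H|>6\epsilon^2/T\}$. The limit as $N\to\infty$ is thus infinitely differentiable there. ∎

## 6 Optimality of the scale of the mean

The idea is to use large rigid blocks to turn a Gaussian field into an almost two-valued one. For two-valued fields, mean-field theory has first-order transitions [Aha78].

*Proof of Proposition 1.8.* Let $R$ be a large absolute constant, and put $J=3R/2$ and $k=\lceil R^4/v\rceil$. Take $n$ spins $\sigma_1,\dots,\sigma_n$ with coupling $J/n$ between each pair, and mark the first one. Join each $\sigma_i$ by an edge of strength $R$ to its own block of $k$ further spins. For now, force the spins within each block to be equal.

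The total field on the $i$-th block is a Gaussian variable $B_i$ with mean $ka$ and variance $kv$. Summing over the block spins leaves a Curie–Weiss model with the i.i.d. fields
$$\xi_i=h_i+\frac12\ln\frac{\cosh(B_i+R)}{\cosh(B_i-R)} .$$
Add to $n^{-1}\sum_i\sigma_i$ an independent centered Gaussian variable of variance $1/(Jn)$. The sum has density proportional to $\exp(-nJs^2/2+\sum_i\ln\cosh(Js+\xi_i))$. By the law of large numbers, the magnetization concentrates, as $n\to\infty$, on the maximizers of
$$\phi(s)=-\frac J2s^2+\mathbb E\ln\cosh(Js+\xi_1).$$

Let $q=\mathbb E\operatorname{sign}(B_1)$, which is an increasing function of $a\sqrt{k/v}$. Let $I$ be the interval of values of $a$ for which $q\in[\frac16,\frac12]$. Since $k\le2R^4/v$, we have $\min I\ge cv$ with $c=c(R)>0$.

Because $\sqrt{kv}\ge R^2$ and $\ln\cosh t=|t|+O(1)$, we have $\mathbb E|\xi_1/R-\operatorname{sign}(B_1)|=O(1/R)$. Thus, uniformly in $v\le1$, $a\in I$ and $s\in\mathbb R$,
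$$\frac{\phi(s)}R=-\frac34s^2+\frac{1+q}2\Big|\frac32s+1\Big|+\frac{1-q}2\Big|\frac32s-1\Big|+O(1/R).$$
The main term has local maxima at $s=-1$, $q$ and $1$, with values $\frac34-q$, $1+\frac34q^2$ and $\frac34+q$. Its global maximizer is $q$ for $q<\frac13$, and $1$ for $q>\frac13$.

Fix $R$ large. Then for $a\in I$ every maximizer of $\phi$ is either at most $0.6$ or at least $0.9$. Only the first kind occurs at the left end of $I$, and only the second kind at the right end.

For $s_1<s_2$, the difference $\phi(s_2)-\phi(s_1)$ is strictly increasing in $a$. Indeed, $\xi_1$ can be realized as a strictly increasing function of $a$, and $\ln\cosh$ is strictly convex. Hence there is $a_*\in I$ such that all maximizers are of the first kind for $a<a_*$ and of the second kind for $a>a_*$. This proves both bounds for $a\in I$, and FKG extends them to all $a$.

Finally, replace the constraint within the blocks by finite couplings. For each $n$, choose them so large that $\mathbb E\langle\sigma_1\rangle_h$ changes by at most $1/n$, uniformly for $a\in I$. ∎
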